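# Jörgens' conjecture and positivity preservation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jörgens conjectured in 1971 that a semibounded, essentially self-adjoint Schrödinger operator on an open set $\Omega\subset\mathbb R^n$ remains essentially self-adjoint when its potential is increased. We decide the conjecture for every $\Omega$. It is true if $n=1$, or if $\Omega=\mathbb R^n$ with $n\le4$, and false in all other cases. On $\mathbb R^3\setminus\{0\}$ it fails even for nonnegative potentials. We also show that essential self-adjointness of the Laplace–Beltrami operator does not imply $L^2$-positivity preservation, answering a question of Bisterzo, Lincastri and Veronelli.

## 1. Introduction

Potentials are real. Manifolds are connected, without boundary, and of dimension $n\ge2$. "ESA" means essentially self-adjoint on $C_c^\infty$, and $H\ge a$ refers to the quadratic form on $C_c^\infty$.

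A Riemannian manifold is *$L^p$-positivity preserving* ($L^p$-PP) if $u\in L^p$ and $(1-\Delta)u\ge0$ imply $u\ge0$. By Kato's inequality, $L^2$-PP implies that $-\Delta+Q$ is ESA for every $0\le Q\in L^2_{\rm loc}$ [Ka, BMS]. Complete manifolds are $L^p$-PP for $1<p<\infty$ [PVV].

Bisterzo, Lincastri and Veronelli [BLV] identify $L^p$-PP with the $L^p$-Liouville property for nonnegative subharmonic functions. They leave open whether ESA of $\Delta$ implies $L^2$-PP ([BLV, §4.2]; see also [Gü, §XIV.5]). By Proposition F below, this is the Laplace–Beltrami version of an older problem.

**Jörgens' conjecture for $\Omega$.** *Let $V\le W$ belong to $L^2_{\rm loc}(\Omega)$. If $-\Delta+V$ is bounded below and ESA on $C_c^\infty(\Omega)$, then $-\Delta+W$ is ESA.*

This is one of the two open problems that conclude Simon's survey [Si, Conjecture 20.1]. It is known for $n=1$ [Ku]. It also holds in settings where every semibounded operator is ESA. These include $\mathbb R^2$ and $\mathbb R^3$ [Sd], and complete manifolds with smooth potentials [Sh]. Positive perturbations were studied further in [Cy, Kap]. To my knowledge no counterexample was known, and the case $\Omega=\mathbb R^4$ was open.

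**Theorem A.** *Let $\Omega\subset\mathbb R^n$ be open and nonempty. Jörgens' conjecture holds for $\Omega$ if and only if $n=1$, or $\Omega=\mathbb R^n$ and $n\le4$.*

For smooth potentials, the conjectured monotonicity characterizes completeness.

**Theorem B.** *A Riemannian manifold is geodesically incomplete if and only if there are smooth $V\le W$ such that $-\Delta+V$ is nonnegative and ESA, while $-\Delta+W$ is not ESA.*

Sign conditions do not save the conjecture.

**Theorem C.** *Let $n\in\{2,3\}$. There are $V,W\in C^\infty(\mathbb R^n\setminus\{0\})$, vanishing for $|x|\ge\frac12$, with*
$$0\le V\le W\le C|x|^{-2}\log^2|x|,$$
*such that $-\Delta+V$ is ESA on $\mathbb R^n\setminus\{0\}$ and $-\Delta+W$ is not.*

**Theorem D.** *Let $M$ be any Riemannian manifold of dimension $n\ge4$, and let $W$ be smooth with $-\Delta+W\ge a$. For every $\varepsilon>0$ there is a smooth $U\ge0$ such that $-\Delta+W-U$ is ESA and bounded below by $a-\varepsilon$. One can arrange that $\operatorname{vol}\{U>0\}<\varepsilon$ and $U\in L^s$ for all $1\le s<2$.*

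In particular, on a ball in $\mathbb R^4$ a purely attractive potential can give a positive ESA operator. The usual confinement criteria, such as [NN], use repulsive potentials. Both restrictions $n\ge4$ and $s<2$ are sharp.

**Theorem E.** *Every noncompact manifold carries a Riemannian metric with the following properties.*

1. *For every $1<p<\infty$, $C_c^\infty$ is a core for the maximal Laplacian in $L^p$. In particular $\Delta$ is ESA.*
2. *$L^p$-PP fails for every $1\le p\le\infty$.*
3. *$-\Delta+Q$ is not ESA for some smooth $Q\ge0$.*

**Proposition F.** *A Riemannian manifold is $L^2$-PP if and only if $-\Delta+Q$ is ESA for every smooth $Q\ge0$.*

Thus in [BLV, Theorem 1.1], implication (1) is an equivalence, while (2) and (6) cannot be reversed.

The counterexamples all insert regions in which every nonzero solution acquires infinite total $L^2$ mass, but which a subsolution can avoid. The use of many small balls is in the spirit of the "crushed ice" problem [RT]. On graphs, ESA was enforced by enlarging the graph in [IKMW].

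**Conventions.** Bounded potentials do not affect ESA. If $H\ge c>0$, then $H$ is ESA if and only if $HC_c^\infty$ is dense in $L^2$, equivalently if $Hu=0$ has no nonzero distributional solution in $L^2$ [RS, Theorem X.26].

We write $\Gamma(r)$ for the Euclidean fundamental solution of $-\Delta$. On each manifold we fix a countable family of nonzero nonnegative test functions whose span is dense in $C_c^\infty$. We let $(f_i)$ list each member of this family infinitely often.

## 2. The cases where the conjecture is true

Write $H_Q=-\Delta+Q$. After adding a constant, $H_W\ge H_V\ge1$, and $H_V$ is ESA. The short known cases are included for completeness.

**Dimension one.** It suffices to treat an interval. Let $u_V,u_W$ solve the two homogeneous equations with $u(c)=0$ and $u'(c)=1$. Neither has another zero. Since
$$(u_W'u_V-u_V'u_W)'=(W-V)u_Vu_W\ge0,$$
we have $0<u_V\le u_W$ to the right of $c$. Two choices of $c$ give independent solutions $u_V$. So if $H_W$ is limit circle at the right endpoint, then so is $H_V$. The left endpoint is symmetric, and Weyl's criterion finishes the proof.

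**The spaces $\mathbb R^n$, $2\le n\le4$.** Let $u\in L^2$ solve $H_Wu=0$. It suffices to show that $u\in L^4_{\rm loc}$. Indeed, then $\Delta u\in L^{4/3}_{\rm loc}$, so $u\in H^1_{\rm loc}$. As $H^1\subset L^4$, we may test with $\chi^2u$ for $\chi\in C_c^\infty$:
$$\int\chi^2u^2\le\int\bigl(|\nabla(\chi u)|^2+W\chi^2u^2\bigr)=\int u^2|\nabla\chi|^2 .$$
Standard cutoffs give $u=0$.

For $n\le3$, $\Delta u\in L^1_{\rm loc}$ gives $u\in L^q_{\rm loc}$ for all $q<3$. Hence $\Delta u\in L^r_{\rm loc}$ for all $r<6/5$, and $u\in L^4_{\rm loc}$.

Now let $n=4$. Work in a small ball $B$ about an arbitrary point.

*Step 1: local positive solutions.* On $H^2\cap H^1_0(B)$ we have $\|\nabla\phi\|_4\le C\|\Delta\phi\|_2$, with $C$ independent of the radius. If $B$ is small, the contraction principle gives, for $Q=V,W$, a solution $\phi_Q\in H^2\cap H_0^1(B)$ of
$$\Delta\phi_Q+|\nabla\phi_Q|^2=Q.$$
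The field $b_Q=\nabla\phi_Q$ is as small as we wish in $L^4(B)$. Put $h_Q=e^{\phi_Q}$. By Trudinger's inequality, $h_Q^{\pm1}\in L^q(B)$ for all $q<\infty$. Moreover $H_Qh_Q=0$.

The difference $\phi=\phi_W-\phi_V$ satisfies $\Delta\phi+(b_V+b_W)\cdot\nabla\phi\ge0$. Testing with $\phi_+$ and using Sobolev's inequality gives $\phi_+=0$. Thus $\theta=h_W/h_V$ satisfies $0<\theta\le1$ and $\theta\in H^2(B)$.

*Step 2: comparison of graph norms.* For $\varphi\in C_c^\infty(B)$ let $X=\nabla\varphi-b_V\varphi\in H_0^1$. Then
$$\operatorname{div}X=-H_V\varphi-b_V\cdot X,\qquad \operatorname{curl}X=b_V\wedge X .$$
Hence $\|X\|_4\le C\|\nabla X\|_2\le C\|H_V\varphi\|_2+C\|b_V\|_4\|X\|_4$, and the last term can be absorbed. Since
$$H_W(\theta\varphi)=\theta\,\bigl[H_V\varphi-2(b_W-b_V)\cdot X\bigr],$$
we obtain
$$\|H_W(\theta\varphi)\|_2\le C\|H_V\varphi\|_2. \tag{2.1}$$
Also $\theta\varphi$ is a bounded, compactly supported $H^2$ function. Mollifying it shows that $\int u\,H_W(\theta\varphi)=0$.

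*Step 3: use of ESA.* Let $\chi\in C_c^\infty(B)$. Then $H_V(\chi h_V)=-h_V(\Delta\chi+2b_V\cdot\nabla\chi)\in L^2$. Since $H_V$ is ESA, $\chi h_V$ is a graph-norm limit of test functions $\varphi_k$.

For $\zeta\in C_c^\infty(B)$ and any test function $\varphi$,
$$\int\bigl(|\nabla(\zeta\varphi)|^2+V\zeta^2\varphi^2\bigr)=\int\bigl(\zeta^2\varphi H_V\varphi+\varphi^2|\nabla\zeta|^2\bigr).$$
As $\|V\|_{L^2(B)}$ is small, the $\varphi_k$ converge in $H^1_{\rm loc}(B)$. After multiplying by a fixed cutoff we may therefore assume $\varphi_k\in C_c^\infty(B)$.

By (2.1), $H_W(\theta\varphi_k)\to H_W(\chi h_W)$ in $L^2$. So $\int u\,H_W(\chi h_W)=0$ for all $\chi$. This says that $z=uh_W\in L^{3/2}(B)$ solves $\Delta z=2\operatorname{div}(b_Wz)$.

*Step 4: regularity.* Let $\Delta^{-1}$ be the Newtonian convolution, and put $Tw=2\Delta^{-1}\operatorname{div}(b_Ww)$. By the Hardy–Littlewood–Sobolev inequality, $T$ is a contraction on $L^q(B)$ for $\frac32\le q\le6$ when $B$ is small. For a cutoff $\chi$,
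$$(1-T)(\chi z)=\Delta^{-1}\bigl[2\operatorname{div}(z\nabla\chi)-z\Delta\chi-2z\,b_W\cdot\nabla\chi\bigr].$$
If $z\in L^q_{\rm loc}$ with $\frac32\le q<4$, the right side is in $L^{q^*}(B)$, where $1/q^*=1/q-1/4$. The Neumann series gives first $z\in L^{12/5}_{\rm loc}$ and then $z\in L^6_{\rm loc}$. Hence $u=z/h_W\in L^4_{\rm loc}$.

This proves the "if" part of Theorem A. ∎

## 3. Nonnegative potentials: proof of Theorem C

In this section $n\in\{2,3\}$ and $B_r=\{|x|<r\}$.

**Lemma 3.1.** *There are $\delta,C>0$ such that for all small $\varepsilon$ there are $A,A'\in C_c^\infty(B_{2\varepsilon}\setminus\{0\})$ with*
$$0\le A\le A'\le C|x|^{-2}\log^2|x|$$
*and the following properties. Let $g,g'$ be the Dirichlet Green functions of $-\Delta+A$ and $-\Delta+A'$ in $B_{4\varepsilon}$ with pole $0$.*

*(a) Every bounded solution of $(-\Delta+A)z=0$ in $B_{4\varepsilon}$ satisfies $|z(0)|\le\varepsilon^\delta\|g\|_2\sup|z|$.*

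*(b) $\|g'\|_2\le\varepsilon^{\delta+n-2}\min_{|x|=3\varepsilon}g'$.*

*Proof.* Put $\mu=(4-n)/2$. Choose open spherical caps $S_0,S_1\subset S^{n-1}$ with disjoint closures. Let $Y_0,Y_1>0$ be their first Dirichlet eigenfunctions, with eigenvalues $\beta(\beta+n-2)$ and $\lambda_1$, where $\beta>0$. As the complement of $S_0$ shrinks to a point, $\beta\to\frac12$ if $n=2$ and $\beta\to0$ if $n=3$. So we may assume $\beta<\mu$.

For $d>1$ put $D=d(d+n-2)$, and define $\alpha>d$ by $\alpha(\alpha+n-2)=D+\lambda_1$. Then $\alpha-d\to0$ as $d\to\infty$. Fix $d$ and $\tau$ with
$$0<\alpha-\mu<\tau<d-\beta. \tag{3.1}$$
Let the *room* $R$ be the part of the cone over $S_0$ inside $B_{1/2}$. Let the *channel* $\mathcal C$ be the cone over $S_1$.

We first work at scale $\varepsilon=1$, with a small parameter $\kappa$. Constants do not depend on $\kappa$. Take a smooth $\eta$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[\frac32,\infty)$. Set
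$$A_0=D|x|^{-2}\,\eta(|x|/\kappa)\,(1-\eta(|x|)).$$
Let $\Psi_0$ be the regular radial solution of $\Delta\Psi_0=A_0\Psi_0$ with $\Psi_0(0)=1$. In $B_1$ it is a fixed nondecreasing function of $t=|x|/\kappa$. It equals $1$ for $t\le1$, and $c_1t^d+c_2t^{2-n-d}$ with $c_1>0$ for $t\ge\frac32$. Thus $\Psi_0\asymp(1+|x|/\kappa)^d$ in $B_1$.

Fix a smooth $\zeta:\mathbb R^n\setminus\{0\}\to[0,1]$ that is homogeneous of degree zero near the origin, vanishes near $\overline R\setminus\{0\}$, and equals $1$ near $(\overline{\mathcal C}\setminus\{0\})\cup\{|x|\ge\frac34\}$. Put
$$\Psi=\Psi_0^{\,\zeta},\qquad Z=\overline{\{0<\zeta<1\}}\setminus B_\kappa.$$
In $B_1\setminus Z$ we have $\Delta\Psi/\Psi=\zeta A_0$. On $Z$ we have $\Delta\Psi/\Psi\le C|x|^{-2}\log^2\kappa$.

Choose $A_1\in C_c^\infty(B_1)$ vanishing on $R\cup\mathcal C\cup B_{\kappa/2}$, with $0\le A_1\le C|x|^{-2}\log^2\kappa$ and equality in the upper bound on $Z$. Define
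$$A=\zeta A_0+A_1,\qquad A'=A_0+A_1 .$$
In $B_1$, $\Psi$ is a supersolution for $A$ and $\Psi_0$ is a supersolution for $A'$. We prove four estimates.

(i) On $\partial B_1$ we have $\Psi\asymp\kappa^{-d}$, and $\Psi(0)=1$. Comparison gives $|z(0)|\le C\kappa^d\sup|z|$.

(ii) Solve $(-\Delta+A)w=1$ in $B_4$ with zero boundary values. Since $A=0$ in $R$, comparison gives $w\ge c(\frac14-|x|^2)|x|^\beta Y_0$ there. As $w$ is nonnegative and superharmonic in $B_{\kappa/2}$, we get $\int g=w(0)\ge c\kappa^\beta$. Hence $\|g\|_2\ge c\kappa^\beta$.

(iii) Let $G'$ be the Dirichlet Green kernel for $A'$ in $B_4$, and let $|y|=3$. Comparison with the Green kernel of the annulus $\frac32<|x|<4$ gives $G'(\cdot,y)\ge c$ on $\partial B_2$. In $\mathcal C$ we have $A'\le D|x|^{-2}$, so $|x|^\alpha Y_1$ is a subsolution there. Thus $G'(x,y)\ge c|x|^\alpha Y_1$ in $\mathcal C\cap B_2$. The mean value property in $B_{\kappa/2}$ gives $g'(y)\ge c\kappa^\alpha$.

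(iv) For $0<|y|<4$, $G'(\cdot,y)$ is a solution in $B_{|y|/4}$, bounded there by $C|y|^{2-n}\log(8/|y|)$. Comparison with $\Psi_0$ gives
$$g'(y)\le C|y|^{2-n}\log(8/|y|)\,(1+|y|/\kappa)^{-d}.$$
Since $d>\mu$, it follows that $\|g'\|_2\le C\kappa^\mu|\log\kappa|$.

Now replace $A$ by $\varepsilon^{-2}A(x/\varepsilon)$, and likewise $A'$, choosing $\kappa^\tau=\varepsilon^\mu$. Values of Green functions are multiplied by $\varepsilon^{2-n}$, and their $L^2$ norms by $\varepsilon^\mu$. We obtain
$$|z(0)|\le C\kappa^{d-\beta-\tau}\|g\|_2\sup|z|,\qquad
\|g'\|_2\le C\kappa^{\tau+\mu-\alpha}|\log\kappa|\;\varepsilon^{n-2}\min_{|x|=3\varepsilon}g'.$$
Both exponents of $\kappa$ are positive by (3.1). Finally, $|\log\kappa|\le C|\log|x||$ on $B_{2\varepsilon}$. ∎

*Proof of Theorem C.* Fix a smooth $0\le Q_*\le1$ that vanishes on $B_1$ and equals $1$ outside $B_2$. Then $-\Delta+Q_*\ge c>0$. For bounded smooth $Q\ge Q_*$ on $\mathbb R^n$, let
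$$G_Q=(-\Delta+Q)^{-1},\qquad u_Q=G_Q(\cdot,0)\in L^2,\qquad \hat u_Q=u_Q/u_Q(o),$$
where $o$ is a fixed point with $|o|=1$.

The $H^2$-closure of $C_c^\infty(\mathbb R^n\setminus\{0\})$ is $\{w\in H^2:w(0)=0\}$. This is because the only elements of $H^{-2}$ supported at $0$ are the multiples of $\delta_0$. Hence
$$\overline{(-\Delta+Q)C_c^\infty(\mathbb R^n\setminus\{0\})}=u_Q^\perp. \tag{3.2}$$
Suppose that $Q$ vanishes near $0$. Take $A,A'$ from Lemma 3.1 and let $\varepsilon\to0$.

*Claim 1. For $f\in C_c^\infty(\mathbb R^n\setminus\{0\})$, $\operatorname{dist}(f,u_{Q+A}^\perp)\to0$.*

The function $z=G_{Q+A}f$ solves the homogeneous equation in $B_{4\varepsilon}$, and $|z|\le G_{Q_*}|f|$. Also $u_{Q+A}\ge g$. By (a), the distance is $|z(0)|/\|u_{Q+A}\|_2\le C_f\,\varepsilon^\delta$.

*Claim 2. The functions $v_\varepsilon=\hat u_{Q+A'}$ converge to $\hat u_Q$ in $L^2$.*

Both functions are positive, solve the same equation for $|x|>2\varepsilon$, vanish at infinity, and equal $1$ at $o$. Harnack's inequality on $|x|=3\varepsilon$ and the maximum principle give $v_\varepsilon\le C\hat u_Q$ for $|x|\ge3\varepsilon$.

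Every locally uniform subsequential limit is therefore an $L^2$ solution on $\mathbb R^n\setminus\{0\}$ with value $1$ at $o$. By (3.2) it equals $\hat u_Q$. Dominated convergence now handles the region $|x|\ge3\varepsilon$.

In $B_{4\varepsilon}$ write $v_\varepsilon=tg'+w$, where $t>0$ and $w\ge0$ is a regular solution. The bound on $v_\varepsilon$ gives $w\le C\Gamma(\varepsilon)$ and $t\min_{|x|=3\varepsilon}g'\le C\Gamma(\varepsilon)$. By (b),
$$\|v_\varepsilon\|_{L^2(B_{4\varepsilon})}\le C\Gamma(\varepsilon)\bigl(\varepsilon^{\delta+n-2}+\varepsilon^{n/2}\bigr)\to0 .$$
This proves Claim 2.

Start with $V_0=W_0=Q_*$. Set $V_i=V_{i-1}+A$ and $W_i=W_{i-1}+A'$, using a scale $\varepsilon_i<\frac18$. By the two claims and (3.2), a small $\varepsilon_i$ gives $\varphi_i\in C_c^\infty(\mathbb R^n\setminus\{0\})$ with
$$\|(-\Delta+V_i)\varphi_i-f_i\|_2<1/i,\qquad \|\hat u_{W_i}-\hat u_{W_{i-1}}\|_2<4^{-i}\|\hat u_{W_0}\|_2 .$$
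We also require that $B_{4\varepsilon_i}$ miss the supports of all earlier $\varphi_j$ and of all earlier added potentials.

The limits $V_\infty\le W_\infty$ are smooth off the origin. The operator $-\Delta+V_\infty$ has dense range, so it is ESA. The $L^2$ limit of $\hat u_{W_i}$ is a nonzero solution for $W_\infty$, so $-\Delta+W_\infty$ is not ESA. Subtracting the bounded function $Q_*$ finishes the proof. ∎

## 4. Two lemmas

Let $(M,g)$ be noncompact, with a smooth positive measure $dm=\omega\,dv$. Put $L=\omega^{-1}\operatorname{div}(\omega\nabla\,\cdot)$. Integrals are taken with respect to $m$. Let $H=-L+V\ge c>0$ with $V$ smooth, and let $G$ be the inverse of its Friedrichs extension.

We use the following standard facts. The kernel of $G$ is positive and symmetric, and it is the increasing limit of Dirichlet Green kernels. With $r=\operatorname{dist}(x,y)\to0$, locally uniformly in $y$,
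$$G(x,y)=\frac{\Gamma(r)}{\omega(y)}(1+o(1)),\qquad \nabla_xG(x,y)=\frac{\Gamma'(r)}{\omega(y)}(\nabla r+o(1)). \tag{4.1}$$
Nonnegativity of such an operator is equivalent to the existence of a positive solution [FS]. Fix $h_0>0$ with $Hh_0=0$. Then
$$H\bigl(h_0F(v/h_0)\bigr)=F'(v/h_0)\,Hv-h_0F''(v/h_0)\,|\nabla(v/h_0)|^2. \tag{4.2}$$

**Lemma 4.1.** *Let $0\le f\in C_c^\infty$ be nonzero, $\xi=Gf$, and $K$ compact. There are nonnegative $\varphi_0\in C_c^\infty(M)$ and $\sigma\in C_c^\infty(M\setminus K)$ such that*
$$H\varphi_0=f-\sigma,\qquad \varphi_0=\xi-G\sigma,\qquad \varphi_0>0\text{ on }K\cup\operatorname{supp}f,$$
*and $\int\xi\sigma$ is as small as we wish.*

*Proof.* Solve $Hv=f$ with zero boundary values in a large smooth domain. Take a smooth convex $F$ that vanishes for $t\le\delta$ and equals $t-2\delta$ for $t\ge3\delta$. Choose $\delta$ so small that $v/h_0>3\delta$ on $K\cup\operatorname{supp}f$. Put $\varphi_0=h_0F(v/h_0)$ and apply (4.2). Finally, $\int\xi\sigma=\int f(\xi-\varphi_0)$, which is small when the domain is large and $\delta$ is small. ∎

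We next concentrate $\sigma$ in tiny balls. For small $\ell$, choose a maximal $\ell$-separated set $\{x_j\}\subset\operatorname{supp}\sigma$. Partition $\operatorname{supp}\sigma$ into Borel sets $Z_j\subset\overline B(x_j,\ell)$. Put $q_j=\int_{Z_j}\sigma=O(\ell^n)$, and discard the indices with $q_j=0$. The balls $B_j=B(x_j,\ell/2)$ are disjoint.

Given radii $\rho_j\le\ell/20$, choose $\pi_j\in C_c^\infty(B(x_j,\rho_j))$ with $\int\pi_j=1$ and $0\le\pi_j\le C/m(B(x_j,\rho_j))$. Set
$$\tilde\sigma=\sum_jq_j\pi_j .$$

From now on the constants $C$, $c$ and those in $\asymp$ depend only on $n$, once $\ell$ is small. The symbols $O$ and $o$ refer to $\ell\to0$. They may depend on all previously fixed data, but they are uniform in $j$ and in the radii.

**Lemma 4.2.**

*(a) On each compact set, $G\tilde\sigma=G\sigma+\sum_j\mathbf 1_{B_j}q_jG\pi_j+O(\ell)$.*

*(b) On $B_j$ we have $\nabla(G\tilde\sigma-q_jG\pi_j)=O(1)$ and*
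$$G\pi_j(x)\asymp\omega(x_j)^{-1}\,\Gamma\bigl(\max\{\operatorname{dist}(x,x_j),\rho_j\}\bigr).$$

*(c) $G\tilde\sigma\to G\sigma$ in $C^1$ on compact sets disjoint from $\operatorname{supp}\sigma$.*

*Proof.* Comparison with $\int\sigma(y)\operatorname{dist}(x,y)^{1-n}dm(y)$ gives
$$\sum_{i:\,x\notin B_i}q_i\operatorname{dist}(x,x_i)^{1-n}=O(1).$$
By (4.1), this proves the gradient bound in (b). It also shows that the cells with $\operatorname{dist}(x,x_i)>3\ell$ contribute $O(\ell)$ to $G(\tilde\sigma-\sigma)(x)$.

There are $O(1)$ other cells. For each of them, $G(\sigma\mathbf 1_{Z_i})(x)=O(\ell^2|\log\ell|)$. The same bound holds for $q_iG\pi_i(x)$ unless $x\in B_i$. This proves (a).

The rest of (b) follows by integrating (4.1). Part (c) follows from the smoothness of the kernel off the diagonal. ∎

## 5. Attractive potentials

In this section $n\ge4$ and $m$ is the Riemannian measure. Theorem D is trivial for compact $M$, so assume that $M$ is noncompact.

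**Lemma 5.1.** *Let $H=-\Delta+W\ge a>b>0$. Let $f,\xi,K$ be as in Lemma 4.1, and let $\varepsilon>0$ and $1\le s<2$. There are $0\le U\in C_c^\infty(M\setminus K)$ and $\varphi\in C_c^\infty(M)$ with*
$$H-U\ge b,\qquad\|(H-U)\varphi-f\|_2<\varepsilon,\qquad \operatorname{vol}(\operatorname{supp}U)+\|U\|_s<\varepsilon .$$
*If $n\ge5$, we can also require $\|\xi U\|_2<\varepsilon$.*

*Proof.* Take $\varphi_0,\sigma$ from Lemma 4.1. Let $G_b$ be the Green operator of $H-b$, and put $k=\varphi_0+G_b\sigma$. Then $k\ge\xi>0$ and $Hk=f+bG_b\sigma$. Since $H-b\ge(1-b/a)H$ and $\varphi_0,G\sigma\le\xi$,
$$\int k\sigma\le\Bigl(1+\frac a{a-b}\Bigr)\int\xi\sigma .$$
So we may fix $\sigma$ with $\int k\sigma$ as small as we wish.

We use Lemma 4.2 for $G_b$, with radii defined by
$$I(\rho_j)=\frac{k(x_j)}{q_j},\qquad\text{where } I(\rho)=\int_\rho^\ell r^{3-n}\,dr. \tag{5.1}$$
This is solvable because $n\ge4$. As $q_j=O(\ell^n)$, we have $\rho_j/\ell\to0$ uniformly. Set
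$$\Phi=G_b\tilde\sigma,\qquad U=\tilde\sigma/\Phi .$$
Then $\Phi>0$ and $(H-U)\Phi=b\Phi$, so $H-U\ge b$.

There are $\eta_j\in C_c^\infty(B_j)$, equal to $1$ on $B(x_j,\rho_j)$, with $\|\Delta\eta_j\|_2^2\le C/I(\rho_j)$. To construct them, let $r=\operatorname{dist}(\cdot,x_j)$. For $n\ge5$ take a fixed cutoff function of $r/\rho_j$. For $n=4$ take a fixed cutoff function of $\log(r/\rho_j)/I(\rho_j)$ that vanishes when its argument exceeds $\frac12$.

By Poincaré's inequality, $\|\eta_j\|_2+\|\nabla\eta_j\|_2\le C\ell\|\Delta\eta_j\|_2$. Hence, for small $\ell$,
$$\|H(k\eta_j)\|_2^2\le Ck(x_j)^2/I(\rho_j)=Cq_jk(x_j). \tag{5.2}$$

Fix a cutoff $0\le\chi\le1$ equal to $1$ near $\operatorname{supp}\varphi_0$, and put
$$\varphi=\chi\Bigl(k-\sum_jk\eta_j-\Phi\Bigr).$$
The function $k-\sum_jk\eta_j$ vanishes on $\operatorname{supp}U$. Therefore
$$(H-U)\varphi-f=b\chi\,(G_b\sigma-\Phi)-\sum_jH(k\eta_j)+[H,\chi](G_b\sigma-\Phi).$$
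The commutator tends to zero by Lemma 4.2(c). By parts (a) and (b) of that lemma,
$$\|\chi(G_b\sigma-\Phi)\|_2^2\le C\sum_jq_j^2I(\rho_j)+o(1)=C\sum_jq_jk(x_j)+o(1).$$
Together with (5.2), this gives
$$\limsup_{\ell\to0}\|(H-U)\varphi-f\|_2^2\le C(1+b^2)\int k\sigma .$$

On $B(x_j,\rho_j)$ we have $U\le\pi_j/G_b\pi_j\le C\rho_j^{-2}$. For fixed $0\le t<2$, $\rho^{n-2t}I(\rho)=O(\ell^{4-2t})$ uniformly in $\rho\le\ell$. So (5.1) gives
$$\sum_j\rho_j^{n-2t}=O(\ell^{4-2t})\sum_j\frac{q_j}{k(x_j)}\to0 .$$
The cases $t=0$ and $t=s$ control the volume of the support and $\|U\|_s$.

If $n\ge5$, then $\rho_j^{n-4}\le q_j/k(x_j)$. Since $\xi\le k$, we get $\|\xi U\|_2^2\le C\sum_jq_jk(x_j)\to C\int k\sigma$. ∎

*Proof of Theorem D.* We may assume $\varepsilon<1$ and, after adding a constant, $a>\varepsilon$. Choose $b_i<a$ decreasing strictly to $a-\varepsilon$, and $s_i\uparrow2$.

Apply Lemma 5.1 successively to $H-U_1-\dots-U_{i-1}$, with data $f_i,b_i,s_i$ and error $2^{-i}\varepsilon$. Choose the compact sets $K_i$ to exhaust $M$ and to contain the supports of all earlier $\varphi_j$.

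The sum $U=\sum U_i$ is locally finite, and $H-U\ge a-\varepsilon$. Also $\|(H-U)\varphi_i-f_i\|_2\to0$. So $H-U$ has dense range and is ESA. The integrability statements follow from Hölder's inequality. ∎

*Proof that the conjecture fails on $\mathbb R^n$ for $n\ge5$.* Let
$$W=-\frac{(n-2)^2}{4|x|^2}\in L^2_{\rm loc}(\mathbb R^n).$$
With $K_0$ the modified Bessel function, $u=|x|^{1-n/2}K_0(|x|)$ is in $L^2$ and solves $(-\Delta+W+1)u=0$ off the origin. Since $r^{-2}\int_{B_r}u\to0$, a cutoff argument shows that it is a distributional solution on $\mathbb R^n$. So $-\Delta+W$ is not ESA on $C_c^\infty(\mathbb R^n)$.

By Hardy's inequality, $H=-\Delta+W+2\ge2$. Run the preceding proof for $H$ on $\mathbb R^n\setminus\{0\}$. At each step the potential is at most $2$. As the origin is polar, $\xi\ge(2-\Delta)^{-1}f_i$, which is bounded below by a positive constant on the unit ball. The last assertion of Lemma 5.1 lets us require $\|U_i\|_{L^2(\{|x|<1\})}\le2^{-i}$.

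Then $V=W-U\le W$ belongs to $L^2_{\rm loc}(\mathbb R^n)$. The operator $-\Delta+V$ is semibounded and ESA on $C_c^\infty(\mathbb R^n\setminus\{0\})$. Its symmetric extension to $C_c^\infty(\mathbb R^n)$ has the same closure, so it is also semibounded and ESA. ∎

*Sharpness of Theorem D.* Let $M$ be a punctured flat torus of dimension $2$ or $3$. Suppose that $U\ge0$ is smooth and $-\Delta-U+\lambda\ge1$ with $\lambda>0$. A positive solution $h_0$ for this operator satisfies $(\lambda-\Delta)h_0\ge0$. It extends as a supersolution across the puncture, so it is the potential of a finite measure. Hence $h_0\in L^2$, and ESA fails.

If $U\in L^2$ on a Euclidean ball, then $1$ and $|x|^2$ lie in the domain of $(-\Delta-U)^*$. This pair violates symmetry, so ESA fails.

## 6. Stable essential self-adjointness

We use the weighted setting of Section 4.

**Lemma 6.1.** *Let $H=1-L$. Suppose that $0\le u\in L^2(m)$ is nonzero and $Hu\le0$ in distributions. Then $-L+Q$ is not ESA for some smooth $Q\ge0$.*

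*Proof.* We first make $u$ smooth, by a variant of the Green-function mollification in [PVV]. Write the measure $\nu=-Hu$ as $\sum\nu_i$. Here $\nu_i\ge0$ has compact support in $D_i$, and the $D_i$ form a locally finite family of smooth relatively compact domains. Let $G_i$ be the Dirichlet Green operator of $D_i$.

We have $G_i\nu_i\in L^2$. Indeed, let $\chi$ be a cutoff in $D_i$ equal to $1$ near $\operatorname{supp}\nu_i$. Near that set, $u+G_i(\chi\nu)$ solves the homogeneous equation and so is smooth, while $G_i\nu_i\le G_i(\chi\nu)$. Away from that set, $G_i\nu_i$ is bounded.

Take a smooth convex $F$ with $F=0$ on $(-\infty,0]$ and $F'=1$ on $[1,\infty)$. For $t_i>0$ put
$$w_i(x)=\int h_0(x)\,F\Bigl(\frac{G_i(x,y)}{h_0(x)}-t_i\Bigr)d\nu_i(y).$$
This function has compact support in $D_i$, and $0\le w_i\le G_i\nu_i$. By dominated convergence, $\|w_i\|_2\le2^{-i}$ for large $t_i$.

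Near the diagonal, the integrand is $G_i(x,y)$ minus a constant multiple of $h_0(x)$. So (4.2) shows that $\nu_i-Hw_i$ is smooth and nonnegative. Thus $u_1=u+\sum w_i$ is a smooth, nonzero, nonnegative $L^2$ subsolution.

Choose a nonzero test function $f$ with $0\le f\le u_1/2$. Lemma 4.1 gives test functions $0\le\varphi^{(i)}\le Gf$ with $H\varphi^{(i)}\le f$, positive on the members of an exhaustion. For sufficiently small $\varepsilon_i>0$ with $\sum\varepsilon_i\le1$, the function
$$u_2=u_1+\sum\varepsilon_i\varphi^{(i)}$$
is smooth, positive and in $L^2$. It satisfies $Hu_2\le f\le u_2/2$.

Put $Q=\frac12-Hu_2/u_2\ge0$. Then $(-L+Q+\frac12)u_2=0$, so $-L+Q$ is not ESA. ∎

*Proof of Proposition F.* One direction is Kato's argument [Ka, BMS]. Conversely, suppose that $L^2$-PP fails. Then $M$ is noncompact. By the Brezis–Kato inequality [PVV], the negative part of a violating function satisfies the hypotheses of Lemma 6.1. ∎

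## 7. Proofs of Theorems B and E

Fix $\gamma\in[0,1]$. For smooth $\psi\ge1$, let
$$L_\psi=(\psi\omega)^{-1}\operatorname{div}(\psi^{1-\gamma}\omega\nabla\,\cdot).$$
This is the weighted Laplacian of $(M,\psi^\gamma g,\psi m)$, and successive changes of this form multiply. For $\gamma=0$ only the measure changes. For $\gamma=2/n$ and $\omega=1$, it is the Laplace–Beltrami operator of $\psi^{2/n}g$.

**Lemma 7.1.** *Let $H=1-L$, and let $h>0$ be smooth with $Hh=0$ outside a compact set. Fix $f,K$ as in Lemma 4.1, a number $\varepsilon>0$, and finitely many exponents $p\in(1,\infty)$. There are a compact set $E\subset M\setminus K$, a smooth $\psi\ge1$ equal to $1$ off $E$, a function $\varphi\in C_c^\infty$, and a smooth $P>0$ such that:*

*(a) $\|(1-L_\psi)\varphi-f\|_{L^p(\psi m)}<\varepsilon$ for the given exponents;*

*(b) $LP=P$ off $E$, $P>h$ on $E$, and $P<\varepsilon$ on $K$.*

*Proof.* Let $K'$ be the closure of a relatively compact domain containing $K\cup\operatorname{supp}f$. Apply Lemma 4.1 with $K'$. We have $\xi\le\|f\|_\infty$ and
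$$\int\sigma\le\int f,\qquad \int h\sigma=\int hf-\int\varphi_0Hh\le\int hf+\int\xi|Hh|=:C_1 .$$
In particular, $\int\xi^{p-1}\sigma$ is small when $\int\xi\sigma$ is small. For $p<2$ this uses Hölder's inequality.

We choose first a large $N\ge1$, then $\sigma$, and finally $\ell$. Define
$$T_j=N\xi(x_j),\qquad q_j\Gamma(\rho_j)=\omega(x_j)T_j,\qquad E_j=\overline B(x_j,5\rho_j),\qquad E=\bigcup_jE_j.$$
The second equation determines $\rho_j$, and $\rho_j/\ell\to0$ uniformly. Put
$$z=\xi-G\tilde\sigma=\varphi_0+G\sigma-G\tilde\sigma.$$
By Lemma 4.2, on $E_j$,
$$q_jG\pi_j\asymp T_j,\qquad |z|\le CT_j,\qquad Lz=z+q_j\pi_j. \tag{7.1}$$

Let $x\in\overline B(x_j,\rho_j)$, $x'\in\partial E_j$ and $y\in\operatorname{supp}\pi_j$. Then $\operatorname{dist}(x,y)\le2\rho_j$ and $4\rho_j\le\operatorname{dist}(x',y)\le6\rho_j$. Integrating the gradient formula in (4.1) gives
$$G(x,y)-G(x',y)\ge c\,\omega(x_j)^{-1}\rho_j^{2-n}.$$
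By Lemma 4.2(b), for small $\ell$,
$$z(x')-z(x)\ge cT_j\,\rho_j^{2-n}/\Gamma(\rho_j)-O(\rho_j)>0 .$$
So there are $a_j<b_j$ with $z\le a_j$ on $\operatorname{supp}\pi_j$ and $z>b_j$ on $\partial E_j$.

Put
$$\Lambda_j=\frac{q_j}{T_j\,m(E_j)}\asymp\frac1{\rho_j^n\,\Gamma(\rho_j)},$$
which exceeds $1$ for small $\ell$. Choose a smooth $F_j:\mathbb R\to[1,\Lambda_j]$ equal to $\Lambda_j$ for $t\le a_j$ and to $1$ for $t\ge b_j$. Define $Y_j$ by $Y_j'=F_j^{\gamma-1}$ and $Y_j(t)=t$ for $t\ge b_j$.

Set $\psi=F_j(z)$ and $\tilde z=Y_j(z)$ on $E_j$. Set $\psi=1$ and $\tilde z=z$ off $E$. Both functions are smooth, and $\psi^{1-\gamma}\nabla\tilde z=\nabla z$. Hence
$$L_\psi\tilde z=\psi^{-1}Lz .$$

Since $0<Y_j'\le1$, we have $|\tilde z|\le CT_j$ on $E_j$. On $\operatorname{supp}\pi_j$ we have $\psi=\Lambda_j$, so $q_j\pi_j/\psi\le CT_j$. By (7.1), therefore,
$$|(1-L_\psi)\tilde z|\le CT_j\quad\text{on }E_j,\qquad \int_{E_j}\psi\,dm\le q_j/T_j .$$
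Off $E$ we have $(1-L_\psi)\tilde z=f$.

Let $\varphi=\chi\tilde z$, where $\chi$ is a fixed cutoff equal to $1$ near $\operatorname{supp}\varphi_0$. The cutoff error tends to zero by Lemma 4.2(c). Thus
$$\|(1-L_\psi)\varphi-f\|_{L^p(\psi m)}^p\le C^p\sum_jq_jT_j^{p-1}+o(1)\longrightarrow C^pN^{p-1}\int\xi^{p-1}\sigma. \tag{7.2}$$

Finally put
$$P=C_0\sum_j\frac{h(x_j)}{T_j}\,q_jG\pi_j .$$
It solves $LP=P$ off $E$. By (7.1), a large dimensional constant $C_0$ gives $P>h$ on $E$. By the symmetry of $G$,
$$\int fP\longrightarrow\frac{C_0}N\int h\sigma\le\frac{C_0C_1}N .$$
Harnack's inequality in the interior of $K'$ bounds $\sup_KP$ by a fixed multiple of $\int fP$. So a large $N$ gives (b), whatever the later choice of $\sigma$. Then (7.2) gives (a) for suitable $\sigma$ and $\ell$. ∎

**Proposition 7.2.** *Suppose $h>0$ and $Lh=h$. There is a smooth $\psi\ge1$ such that $(1-L_\psi)C_c^\infty$ is dense in $L^p(\psi m)$ for all $1<p<\infty$. Moreover, there is a continuous $u\not\equiv0$ with*
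$$0\le u\le h,\qquad L_\psi u\ge u,\qquad u=0\text{ wherever }\psi\ne1 .$$

*Proof.* Fix $o\in M$. Apply Lemma 7.1 repeatedly, each time to the weighted manifold already constructed and with the same $h$. At step $i$ use $f_i$, the exponents $1+1/i$ and $1+i$, and the error $4^{-i}h(o)$.

Let the sets $K_i$ exhaust $M$. Let them contain $o$, all earlier sets $E$, and the supports of all earlier $\varphi_j$ and $f_j$. Then $\psi=\prod\psi_i$ is a locally finite product, and later steps do not change earlier errors. By interpolation, $(1-L_\psi)\varphi_i-f_i\to0$ in every $L^p(\psi m)$ with $1<p<\infty$. This proves density.

The series $P=\sum P_i$ converges locally uniformly, and $P(o)<h(o)$. Let $E_\infty$ be the union of the sets $E$, which is closed. Off $E_\infty$ all the operators coincide, and $L(h-P)=h-P$ there. Near $E_\infty$ we have $h-P<0$. So $u=(h-P)_+$ has the required properties. ∎

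It remains to find suitable functions $h$.

**Lemma 7.3.** *Suppose $m(M)<\infty$ and, for some bounded nonzero $\pi\ge0$,*
$$\Bigl|\int w\pi\,dm\Bigr|\le\int|\nabla w|\,dm\qquad\text{for all }w\in C_c^\infty. \tag{7.3}$$
*Then $Lh=h$ has a solution with $0<h\le1$.*

*Proof.* Let $G$ be the Green operator of $1-L$. Then $0\le G1\le1$ and $G1\in W_0^{1,2}(m)$. By (7.3), $1\notin W_0^{1,2}(m)$. So $h=1-G1$ is a nonzero nonnegative solution. It is positive by the strong maximum principle. ∎

*Proof of Theorem E.* A closed tubular neighbourhood of a properly embedded ray gives a properly embedded tube $T=[0,1)\times\overline B^{\,n-1}$ in $M$. Choose a metric $g$ that is the flat product on $T$. After shrinking it conformally away from $T$, we may assume that it has finite volume.

Integrating along the tube gives (7.3) with $\pi=\mathbf 1_T$. Apply Lemma 7.3 and then Proposition 7.2 with $\gamma=2/n$. Equip $M$ with the metric $\psi^{2/n}g$.

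The function $u$ is bounded, and $\{u>0\}$ has finite volume. So $u\in L^p$ for all $1\le p\le\infty$. Since $(1-\Delta)(-u)\ge0$, assertion 2 follows. Lemma 6.1 gives assertion 3.

For assertion 1, let $w,\Delta w\in L^p$. Choose test functions $\varphi_k$ with $(1-\Delta)\varphi_k\to(1-\Delta)w$ in $L^p$. The standard inequality $\|\varphi\|_p\le\|(1-\Delta)\varphi\|_p$ shows that $\varphi_k$ converges in graph norm to some $w'$. The difference $w-w'$ annihilates $(1-\Delta)C_c^\infty$, which is dense in $L^{p'}$. Hence $w=w'$. ∎

*Proof of Theorem B.* On a complete manifold, every semibounded Schrödinger operator with smooth potential is ESA [Sh]. So suppose that $(M,g)$ is incomplete. There is a unit-speed geodesic $c:[0,t_*)\to M$, with $t_*<\infty$, that leaves every compact set.

Choose $t_i\uparrow t_*$ so that each arc $c([t_i,t_{i+1}])$ lies in a coordinate ball in which Riemannian and Euclidean lengths differ by a factor of at most $2$. Put $l_i=5(t_{i+1}-t_i)$.

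Let $\vartheta_i$ be smooth probability measures supported very near $c(t_i)$. We may assume that for $x\in\operatorname{supp}\vartheta_i$ and $y\in\operatorname{supp}\vartheta_{i+1}$, the coordinate segment $s\mapsto(1-s)x+sy$ has speed at most $l_i$.

Let $\mu_i$ be the image of $\vartheta_i\otimes\vartheta_{i+1}\otimes ds|_{[0,1]}$ under $(x,y,s)\mapsto(1-s)x+sy$. It has a smooth density, because $\max\{s,1-s\}\ge\frac12$. For $w\in C_c^\infty$,
$$\Bigl|\int w\,d\vartheta_i-\int w\,d\vartheta_{i+1}\Bigr|\le l_i\int|\nabla w|\,d\mu_i .$$
The supports of the $\mu_i$ form a locally finite family, and $\sum l_i<\infty$.

Let $m=\omega\,dv$ be the sum of $\sum l_i\mu_i$ and any smooth positive finite measure. Telescoping gives (7.3), with $\pi$ the density of $\vartheta_0$ with respect to $m$.

Apply Lemma 7.3 and then Proposition 7.2 with $\gamma=0$. The operator $-L_\psi$ is nonnegative and ESA in $L^2(\psi m)$. The subsolution $u$ lies in $L^2(\psi m)$. By Lemma 6.1, $-L_\psi+Q$ is not ESA for some smooth $Q\ge0$.

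Multiplication by $\Phi=(\psi\omega)^{1/2}$ is unitary from $L^2(\psi m)$ to $L^2(dv)$ and preserves $C_c^\infty$. It carries $-L_\psi$ to $-\Delta+V$ with $V=\Delta\Phi/\Phi$. Take $W=V+Q$. ∎

*Completion of the proof of Theorem A.* Section 2 treats the positive cases, and Section 5 treats $\mathbb R^n$ for $n\ge5$. If $n\ge2$ and $\Omega\ne\mathbb R^n$, every component of $\Omega$ is incomplete. Apply Theorem B on each component and take the direct sum. ∎
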